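```latex
\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[left=1.1in,right=1.1in]{geometry}
\numberwithin{equation}{section}

\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ep}{\epsilon}
\newcommand{\dee}{\mathrm{d}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{\bf Anomalous Exponents for\\ Stochastic Continuity Equations\\
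with Kraichnan Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study steady states of the forced stochastic continuity equation on $\R^n$
driven by incompressible Kraichnan noise of H\"older exponent $\xi/2$. We prove
the two formulas predicted in 1995--96 for the scaling exponents of the
structure functions. The exponent of order $p$ falls short of its dimensional
value by $\frac{p(p-2)}{2(n+2)}\xi+O(\xi^2)$ as $\xi\to0$, and by
$\frac{p(p-2)}{2n}\xi+O(n^{-2})$ as $n\to\infty$. The first formula is proved
for every real $p\ge2$, uniformly in the diffusivity, together with a lognormal
limit law. For even $p$ we show, in both regimes, that the exponent exists and
is independent of the forcing, that the rescaled correlations converge to a
unique zero mode, and that the formal perturbation series is asymptotic to all
orders.
\end{abstract}

\section{Introduction and Motivation}

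Our subject is the forced It\^o continuity equation
\begin{equation}\label{eq:spde}
\partial_tf-\frac12\partial_i\partial_j(\sigma^k_i\sigma^k_jf)
+\Div(\sigma^kf)\dot W^k=\kappa\Delta f+\dot F
\end{equation}
on $\R^n$, $n\ge2$, with summation over repeated indices. The $W^k$ are
independent Brownian motions, $\kappa\in(0,1]$ is the diffusivity, and $F$ is an
independent Wiener process with smooth spatial covariance $\chi(x-y)$. The
$\sigma^k$ are the divergence free fields of the Kraichnan model \cite{Kr68}:
\begin{equation}\label{eq:cov}
\begin{gathered}
\sigma^k(x)\otimes\sigma^k(y)=\cC(x-y),\qquad
\cC(z)=\int_{\R^n}\cos(q\cdot z)\,\Pi_q\,w_m(q)\,\dee q,\\
\Pi_q=I-\frac{q\otimes q}{|q|^2},\qquad
w_m(q)=c_\xi\,(m^2+|q|^2)^{-\frac{n+\xi}2}.
\end{gathered}
\end{equation}
Here $\xi\in(0,2)$, the parameter $m\in(0,1]$ is an infrared cutoff, and $c_\xi$
is a normalizing constant. We write $\gamma=2-\xi$ throughout.

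The behavior of \eqref{eq:spde} depends on whether the noise has a derivative.
Extending the theory of DiPerna and Lions \cite{DL}, Punshon-Smith \cite{PS}
showed that for $\kappa=0$, $F=0$ and coefficients in $W^{1,2}_{\rm loc}$, every
bounded weak solution is \emph{renormalized}. For divergence free coefficients
this means that $\Gamma(f)$ solves the same equation as $f$. The Kraichnan
model, which is one of the motivations of \cite{PS}, lies beyond this threshold.
The defect $\kappa\Gamma''(f)|\nabla f|^2$ in the renormalized equation survives
as $\kappa\to0$; in a steady state $2\kappa\E|\nabla f|^2=\chi(0)$ for every
$\kappa$.

The main question about the model is how this defect and the increments of $f$
are distributed. It is usually posed for the \emph{structure functions} of the
steady state,
\[
S_p(r)=\E|f(x+z)-f(x)|^p,\qquad |z|=r,
\]
in the inertial range $\kappa^{1/\xi}\le r\le1$. One expects
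$S_p(r)\approx r^{\zeta_p}$. A classical computation gives $\zeta_2=\gamma$, and
dimensional analysis suggests $\zeta_p=p\gamma/2$. Kraichnan \cite{Kr94} argued
that this is wrong for $p>2$. Soon afterwards Gaw\k{e}dzki and Kupiainen
\cite{GK} (for $p=4$) and Bernard, Gaw\k{e}dzki and Kupiainen \cite{BGK} (for
even $p$) derived
\begin{equation}\label{eq:GK}
\zeta_p=\frac p2(2-\xi)-\frac{p(p-2)}{2(n+2)}\,\xi+O(\xi^2),\qquad\xi\to0,
\end{equation}
while Chertkov, Falkovich, Kolokolov and Lebedev \cite{CFKL} and Chertkov and
Falkovich \cite{CF} derived
\begin{equation}\label{eq:CFKL}
\zeta_p=\frac p2(2-\xi)-\frac{p(p-2)}{2n}\,\xi+O(n^{-2}),\qquad n\to\infty.
\end{equation}
These papers, and that of Shraiman and Siggia \cite{SS}, attribute the
correction to \emph{zero modes}. These are homogeneous solutions of the unforced
equations for the correlation functions. The expansion in $\xi$ was continued by
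renormalization group methods in \cite{AAV}, and the anomaly was measured
numerically in \cite{FMV}. See \cite{FGV} for a survey.

The derivations of \eqref{eq:GK} and \eqref{eq:CFKL} are formal, and both
perturbations are singular. For every $\xi>0$ the relevant operator degenerates
where two points collide, although it formally tends to a Laplacian as
$\xi\to0$. The structure functions are evaluated exactly on this set. As
$n\to\infty$ the operator becomes one of first order. One must also show that
the steady state has a nonzero component along the proposed zero mode, and that
no other solution dominates it as $\kappa\to0$.

On the mathematical side, the inviscid equation was solved by Le Jan and Raimond
\cite{LJR}, and the correlation functions were constructed by Eyink and Xin
\cite{EX} and Hakulinen \cite{Ha}. Anomalous dissipation, anomalous
regularization and the energy spectrum are now well understood
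\cite{Ro24,GGM,DGP,Ro25}. These are statements about second moments. A rigorous
understanding of the predicted asymptotics of $\zeta_p$ is posed as a problem in
the recent notes of Drivas \cite{Dr}, and we know of no earlier proof of
\eqref{eq:GK} or \eqref{eq:CFKL}. We prove both.

Our first result does not require $p$ to be an integer. Steady states, and the
hypotheses on $\chi$, are specified in Section \ref{sec:prelim}.

\begin{thm}\label{thm:real}
Fix $n\ge2$, $\chi$ and a real number $p\ge2$, and put
$a_p=\frac{p(p-2)}{2(n+2)}$. There are $\xi_0>0$ and $K<\infty$ such that, for
all $\xi\le\xi_0$ and $\kappa,m\in(0,1]$, every steady state satisfies
\begin{equation}\label{eq:main}
K^{-1}r^{\frac{p\gamma}2-a_p\xi+K\xi^2}\le S_p(r)\le
Kr^{\frac{p\gamma}2-a_p\xi-K\xi^2},\qquad\kappa^{1/\xi}\le r\le1,
\end{equation}
as well as
\begin{equation}\label{eq:diss}
K^{-1}\kappa^{-a_p+K\xi}\le\E\big(\kappa|\nabla f|^2\big)^{p/2}
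\le K\kappa^{-a_p-K\xi}.
\end{equation}
\end{thm}

A correction that is quadratic in $p$ is the signature of the lognormal law
proposed by Kolmogorov and Obukhov \cite{Ko}. That law holds here as a limit
theorem.

\begin{thm}\label{thm:lognormal}
Fix $n$, $\chi$ and $\tau>0$. Let $\xi,\kappa,r\to0$ with $r^\xi\to e^{-\tau}$,
the cutoff $m\in(0,1]$ being arbitrary. Then, for steady states and $|z|=r$,
\[
\frac{f(z)-f(0)}r\longrightarrow\sqrt{\frac{\chi(0)}n}\;\cN\,
\exp\bigg(\sqrt{\frac\tau{n+2}}\;\cN'+\frac{n\tau}{2(n+2)}\bigg)
\]
in law, where $\cN$ and $\cN'$ are independent standard normal variables.
\end{thm}

The proofs begin like a proof of renormalizability: we mollify the equation and
apply It\^o's formula to a nonlinear function. In \cite{PS} the term that
dictates the regularity of the noise is the square of a commutator. Here the
corresponding term does not vanish with the mollification scale. It drives an
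exact differential equation in that scale, which nearly closes when $\xi$ is
small.

For even $p$ we can justify the zero mode picture in full. Set
\begin{equation}\label{eq:u}
u(\x)=\E\prod_{i=1}^p\big(f(x_i)-f(x_{p+i})\big),\qquad\x=(x_1,\dots,x_{2p}),
\end{equation}
and let $\cM_0$ be the scale invariant operator defined in \eqref{eq:M} below.

\begin{thm}\label{thm:zero}
Let $p\ge2$ be even. Assume one of the following:
\begin{itemize}
\item[(a)] $n\ge2$, and $\xi$ is small enough, depending on $n$ and $p$;
\item[(b)] $\xi\in(0,2)$, and $n$ is large enough, depending on $\xi$ and $p$.
\end{itemize}
Then there are a number $\zeta_p$ and a continuous solution $Z$ of $\cM_0Z=0$,
homogeneous of degree $\zeta_p$, both depending only on $p,n,\xi$, such that
\begin{equation}\label{eq:conv}
\frac{u(r\x)}{S_p(r)}\longrightarrow Z(\x)\qquad\text{as }\;r+\kappa r^{-\xi}\to0.
\end{equation}
For each $\chi$ the convergence is locally uniform in $\x$, and uniform in $m$
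and in the steady state. In particular $S_p(r)=r^{\zeta_p+o(1)}$ as $r\to0$ with
$\kappa\le r^\xi$.

The exponent $\zeta_p$ has an asymptotic expansion to all orders, in powers of
$\xi$ in case (a) and of $1/n$ in case (b). Its coefficients are those of formal
perturbation theory, and it begins with \eqref{eq:GK} and \eqref{eq:CFKL}
respectively.
\end{thm}

We do not claim that these series converge. When $p$ is not even we prove the
bounds \eqref{eq:main}, but not the existence of an exact exponent.

Several of the ideas come from earlier work. That powers of the coarse grained
gradient govern the structure functions is the picture of \cite{AAV}. The formal
computations in Section \ref{sec:zero} are versions of those in
\cite{GK,BGK,CFKL,CF}, and the compactness argument there is in the tradition of
Avellaneda and Lin \cite{AL}. A perturbative approach through Kolmogorov
multipliers is developed in \cite{MT}. Among rigorous works the closest in
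spirit concern time independent drifts: Morfe, Otto and Wagner \cite{MOW} relate
a critical drift to geometric Brownian motion on $\mathrm{SL}(n)$, and
Armstrong, Bou-Rabee and Kuusi \cite{ABK} prove superdiffusion and anomalous
regularization for self-similar drifts.

\subsection{Overview}

Section \ref{sec:prelim} defines steady states and derives the equation in the
mollification scale. In Section \ref{sec:small} we show that for small $\xi$ the
solution is nearly affine on every scale, and deduce Theorems \ref{thm:real} and
\ref{thm:lognormal}. In Section \ref{sec:zero} we reduce \eqref{eq:conv} to one
estimate on zero modes, prove that estimate in both regimes, and obtain the
expansions. Steady states are constructed in the Appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and Definitions}

We fix a radial, positive definite Schwartz function $\chi\ne0$. If $n=2$ we
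assume $\int\chi=0$, since otherwise the variance of $f$ grows without bound. We
write $\langle\,,\rangle$ for the $L^2(\R^n)$ pairing and $\|\cdot\|_p$ for the
norm of $L^p(\Omega)$. Constants never depend on $\kappa$, $m$ or the steady
state. In Sections \ref{sec:prelim} and \ref{sec:small} they may depend on
$n,\chi,p,\xi$, but they are \emph{uniform in $\xi\in(0,1]$}.

For $m\ge0$ let
\[
D_m(z)=\int_{\R^n}(1-\cos q\cdot z)\,\Pi_q\,w_m(q)\,\dee q .
\]
For $m>0$ we have $\cC=c_0I-D_m$, where $\cC(0)=c_0I$. The matrix $D_m$ is
isotropic, divergence free, locally H\"older continuous and smooth off the
origin, and $D_m(\ell z)=\ell^\xi D_{m\ell}(z)$. We choose $c_\xi$ so that
\begin{equation}\label{eq:D0}
D_0(z)=|z|^\xi\Big(I+\frac\xi{n-1}\Pi_z\Big).
\end{equation}
Taking the trace and using
$\int(1-\cos q_1)|q|^{-n-\xi}\dee q=|S^{n-1}|/\xi+O(1)$ gives
\begin{equation}\label{eq:cxi}
c_\xi|S^{n-1}|=\frac{n}{n-1}\,\xi\,(1+O(\xi)).
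\end{equation}
Since $0\le w_0-w_m\lesssim w_0\min(1,m^2|q|^{-2})$ and
$1-\cos s\le2|s|^{1+\xi/2}$,
\begin{equation}\label{eq:IR}
|D_m(z)-D_0(z)|\lesssim\xi\,m^{\gamma/2}|z|^{1+\xi/2}.
\end{equation}
For $\xi\le1$ and $m\le 1$ it follows that
\begin{equation}\label{eq:nearI}
|D_m(\ell z)-\ell^\xi I|\lesssim\xi(1+\ell)\,\ell^\xi\big(|z|^{-1/2}+|z|^2\big).
\end{equation}
Finally, the function $A(r)=2\kappa+e_1\cdot D_m(re_1)e_1$ satisfies
\begin{equation}\label{eq:A}
\kappa+\min(r,1)^\xi\lesssim A(r)\le2\kappa+r^\xi .
\end{equation}
For the lower bound, keep only the frequencies $|q|\ge\max(1,1/r)$.

\begin{definition}\label{def:steady}
A \emph{steady state} is a measurable random field $f$ on $\R^n$ with the
following properties.
\begin{enumerate}
\item Its law is invariant under translations and under $O(n)$. For each
$s<\infty$ the map $x\mapsto f(x)$ is continuous into $L^s(\Omega)$, and
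$\|f(0)\|_s\le M_s$.
\item Let $\psi=(\psi_i)$ be a finite family of Schwartz functions and
$Y=\langle f,\psi\rangle$. For every $\Gamma\in C^2$ with polynomially bounded
second derivatives,
\begin{equation}\label{eq:steady}
\begin{aligned}
\E\Big[&(2\kappa+c_0)\,\partial_i\Gamma(Y)\langle f,\Delta\psi_i\rangle
+\partial_i\partial_j\Gamma(Y)\langle\chi*\psi_i,\psi_j\rangle\\
&+\partial_i\partial_j\Gamma(Y)\iint\nabla\psi_i(x)\cdot\cC(x-y)\nabla\psi_j(y)
f(x)f(y)\,\dee x\,\dee y\Big]=0.
\end{aligned}
\end{equation}
\end{enumerate}
\end{definition}

By It\^o's formula, \eqref{eq:steady} says that $\E\Gamma(Y)$ does not change
under \eqref{eq:spde}. The $M_s$ are any fixed constants at least as large as
those of Lemma \ref{lem:exist}, where steady states are obtained as long time
limits of \eqref{eq:spde}.

Every $z\in\R^n$ is a sum of at most $2+|z|/r$ vectors of length $r$. Hence
\begin{equation}\label{eq:subadd}
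S_p(s)^{1/p}\le(2+s/r)\,S_p(r)^{1/p},\qquad r,s>0.
\end{equation}
We also need Kraichnan's formula for $S_2$. By \eqref{eq:steady} with
$\Gamma(y)=y_1y_2$, the covariance $G$ of $f$ solves
$\Div((2\kappa I+D_m)\nabla G)=-\chi$. It is radial and bounded near the origin,
so
\[
S_2(r)=2\int_0^r\frac{\int_{|z|<s}\chi}{|S^{n-1}|\,s^{n-1}A(s)}\,\dee s .
\]
With \eqref{eq:A} and \eqref{eq:subadd} this gives
\begin{equation}\label{eq:S2}
S_2(r)\lesssim\min\big(1,r^\gamma,r^2/\kappa\big),\qquad
S_2(r)\gtrsim\frac{r^2}{\kappa+r^\xi}\quad\text{for }r\le1 .
\end{equation}

\subsection{The Renormalized Form at a Fixed Scale}

Let $\eta_\ell$ be the centered Gaussian density with covariance $\ell^2I$, so
that $\partial_\ell\eta_\ell=\ell\Delta\eta_\ell$, and let $f_\ell=\eta_\ell*f$.
For $k\in\{1,2\}$ let $\psi_i$ be the components of $(-\nabla)^k\eta_\ell$, so
that $\langle f,\psi\rangle=\nabla^kf_\ell(0)$. Define
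\begin{gather*}
\nu(\ell)=2\kappa+\ell^\xi,\qquad
(X_\ell)_{ij}=\langle\chi*\psi_i,\psi_j\rangle,\qquad
\cQ_\ell(g,h)=\iint J_\ell(x,y)g(x)h(y)\,\dee x\,\dee y,\\
J_\ell(x,y)_{ij}=\nabla\psi_i(x)\cdot\big(\ell^\xi I-D_m(x-y)\big)\nabla\psi_j(y).
\end{gather*}

\begin{lem}\label{lem:flow}
For every steady state and every $\Gamma$ as in Definition \ref{def:steady},
\begin{equation}\label{eq:flow}
-\frac{\nu(\ell)}\ell\,\partial_\ell\,\E\,\Gamma\big(\nabla^kf_\ell(0)\big)
=\E\Big[\nabla^2\Gamma\big(\nabla^kf_\ell(0)\big):\big(\cQ_\ell(f,f)+X_\ell\big)\Big].
\end{equation}
The form $\cQ_\ell$ vanishes when either argument is constant, and
$|X_\ell|\lesssim1$. If $\xi\le1$, then
\begin{equation}\label{eq:kernel}
\iint|J_\ell(x,y)|\Big(1+\frac{|x|}\ell\Big)^3\Big(1+\frac{|y|}\ell\Big)^3
\dee x\,\dee y\lesssim\xi(1+\ell)\,\ell^{\xi-2k-2}.
\end{equation}
\end{lem}

\begin{proof}
The quantity $\E\Gamma(\langle f,\psi(\cdot+z)\rangle)$ does not depend on $z$.
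Its Laplacian at $z=0$ is
\[
\E\Big[\partial_i\Gamma(Y)\langle f,\Delta\psi_i\rangle
+\partial_i\partial_j\Gamma(Y)\langle f,\nabla\psi_i\rangle\cdot
\langle f,\nabla\psi_j\rangle\Big]=0 .
\]
Subtract $c_0-\ell^\xi$ times this identity from \eqref{eq:steady}, and use
$\ell\Delta\psi=\partial_\ell\psi$. The result is \eqref{eq:flow}. The remaining
claims follow from $\Div D_m=0$, the smoothness of $\chi$, and \eqref{eq:nearI}.
\end{proof}

\begin{remark}
The subtraction removes the sweeping of small scales by large ones. If one takes
$\psi=\eta_\ell$ and replaces $\ell^\xi I$ by $D_m(x)+D_m(y)$, then
$\cQ_\ell(f,f)$ becomes the sum of the squared commutators of \cite{PS}.
\end{remark}

\section{Scaling for Very Rough Noise}\label{sec:small}

In this section $p\ge2$ is real and $\xi\le1/2$. We put
\[
\alpha(\ell)=\|\nabla f_\ell(0)\|_p,\qquad\beta(\ell)=\|\nabla^2f_\ell(0)\|_p,
\qquad\theta=\frac1{2p},\qquad\ep=\ep(\ell)=\sqrt\xi+\ell .
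\]
By homogeneity and the semigroup property of $\eta_\ell$, the functions $\alpha$
and $\beta$ are nonincreasing, and
\begin{equation}\label{eq:bern}
\|\nabla^{j+1}f_\ell(0)\|_p\lesssim\ell^{-1}\|\nabla^jf_{\ell/2}(0)\|_p .
\end{equation}

\subsection{Regularization Lemmas}

The right side of \eqref{eq:flow} involves $f$ on all scales below $\ell$. We
control these scales by a maximum principle in $\ell$.

\begin{lem}\label{lem:slow}
There are $\xi_0,\ell_0>0$ such that, for $\xi\le\xi_0$ and
$0<t\le\ell\le\ell_0$,
\[
1\lesssim\alpha(\ell)\le\alpha(t)\le(\ell/t)^\theta\alpha(\ell),\qquad
\ell\beta(\ell)\lesssim\ep\,\alpha(\ell).
\]
\end{lem}

\begin{proof}
By \eqref{eq:S2} we have $\|f(0)-f_\ell(0)\|_2\lesssim\ell^{1/2}$. Therefore
$1\lesssim S_2(1)^{1/2}\le C\ell^{1/2}+\alpha(\ell)$, and $\alpha\gtrsim1$ on
$(0,\ell_0]$ if $\ell_0$ is small.

Next, $\|\nabla f_s(0)\|_2\lesssim s^{-1/2}$ and
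$\|\nabla f_s(0)\|_{2p}\lesssim s^{-1}$. Interpolation gives
$\alpha(s)\lesssim s^{-1+1/(2p-2)}$, so $s^{1-\theta}\alpha(s)\to0$ as $s\to0$.
This function thus attains its maximum over $(0,\ell]$ at some point $s$. At
that point \eqref{eq:bern} gives
\[
\|f(x)-f_s(x)\|_p\le\int_0^st\,\|\Delta f_t(0)\|_p\,\dee t
\lesssim\int_0^s\alpha(t/2)\,\dee t\lesssim s\,\alpha(s),
\]
and hence
\begin{equation}\label{eq:osc}
\|f(x)-f_s(0)\|_p\lesssim(s+|x|)\,\alpha(s).
\end{equation}
Apply \eqref{eq:flow} with $k=1$ and $\Gamma=|\cdot|^p$, replacing $f$ by
$f-f_s(0)$ in $\cQ_s$. By \eqref{eq:kernel}, \eqref{eq:osc}, H\"older's
inequality and $\nu(s)\ge s^\xi$,
\[
-s\,\partial_s\alpha^p\lesssim s^{2-\xi}\alpha^{p-2}
\big(\xi s^{\xi-2}\alpha^2+1\big)\lesssim(\xi+s)\,\alpha^p .
\]
For small $\xi_0$ and $\ell_0$ this yields
\begin{equation}\label{eq:slope}
-s\,\alpha'(s)\le\theta\,\alpha(s).
\end{equation}
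Since $\theta<1-\theta$, the function $s^{1-\theta}\alpha(s)$ has positive
derivative at its maximum point, which must therefore be $\ell$. As $\ell$ was
arbitrary, \eqref{eq:osc} and \eqref{eq:slope} hold for every $s\le\ell_0$. This
proves the claims about $\alpha$.

The same estimate with $k=2$ gives
$-\partial_s\beta^2\lesssim(\xi s^{-3}+1)\alpha(s)^2$ wherever $\beta>0$.
Integrate over $[\ell,\ell_0]$, using $\alpha(s)\le\alpha(\ell)$ and
$\beta(\ell_0)\lesssim1\lesssim\alpha(\ell)$. We obtain
$\beta(\ell)^2\lesssim(\xi\ell^{-2}+1)\alpha(\ell)^2$.
\end{proof}

From now on we write $Y=Y_\ell=\nabla f_\ell(0)$ and
\begin{equation}\label{eq:decomp}
f(x)=f_\ell(0)+L(x)+R(x),\qquad L(x)=x\cdot Y .
\end{equation}
The next lemma shows that $R$ has relative size $\ep$, while its correlation
with $Y$ has relative size $\ep^2$.

\begin{lem}\label{lem:R}
Let $\xi\le\xi_0$, $\ell\le\ell_0$ and $\alpha=\alpha(\ell)$. Then
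\begin{equation}\label{eq:R1}
\|R(x)\|_p\lesssim\ep\,\ell\alpha\,(1+|x|/\ell)^2 .
\end{equation}
If $\Psi$ is odd and $|\Psi(y)-\Psi(y')|\lesssim(|y|+|y'|)^{p-2}|y-y'|$, then
\begin{equation}\label{eq:R2}
\big|\E[\Psi(Y)R(x)]\big|\lesssim\ep^2\ell\,\alpha^p(1+|x|/\ell)^3 .
\end{equation}
\end{lem}

\begin{proof}
We have
\begin{equation}\label{eq:Rform}
R(x)=-\int_0^\ell t\,\Delta f_t(x)\,\dee t
+\int_0^1(1-s)\,x\cdot\nabla^2f_\ell(sx)x\,\dee s .
\end{equation}
By Lemma \ref{lem:slow}, $\beta(t)\les\relax sim\ep\alpha t^{-1}(\ell/t)^\theta$
for $t\le\ell$, and \eqref{eq:R1} follows. Using \eqref{eq:bern} we also get
\[
\|\nabla f_t(x)-Y\|_p\lesssim\int_t^\ell\beta(s/2)\,\dee s+|x|\beta(\ell)
\lesssim\ep\alpha\,(\ell/t)^\theta(1+|x|/\ell).
\]
Reflection through the point $x$ preserves the law of $f$. It changes the sign
of $\nabla f_t(x)$ and fixes $\nabla^2f_t(x)$. Hence
$\E[\Psi(\nabla f_t(x))\nabla^2f_t(x)]=0$, and
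\[
\big|\E[\Psi(Y)\nabla^2f_t(x)]\big|
\lesssim\alpha(t)^{p-2}\|\nabla f_t(x)-Y\|_p\,\beta(t)
\lesssim\ep^2\alpha^p\,t^{-1}(\ell/t)^{1/2}(1+|x|/\ell).
\]
Inserting this in \eqref{eq:Rform} proves \eqref{eq:R2}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:real}}

\begin{proof}
We use \eqref{eq:flow} with $k=1$ and $\Gamma(y)=|y|^\omega$. Here $\omega=p$,
but for later use we also allow complex $\omega$ with
$\mathrm{Re}\,\omega=p>2$. Constants may then depend on $\omega$. Put
\[
\lambda(\omega)=\frac{\omega(\omega+n)}{2(n+2)},\qquad\text{so that}\quad
\lambda(p)=\frac p2+a_p .
\]

\noindent{\bf Step 1 (The affine part):}
Integrate by parts in $x$ and $y$, using $\Div D_m=0$. Since $\int\psi_i=0$, we
may then replace $\ell^\xi I-D_m$ by $\cC$. This gives
\[
\cQ_\ell(L,L)=\int q\otimes q\,|\Pi_qY|^2e^{-\ell^2|q|^2}w_m\,\dee q
=\frac{(n+1)|Y|^2I-2Y\otimes Y}{n(n+2)}\int|q|^2e^{-\ell^2|q|^2}w_m\,\dee q,
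\]
where we averaged over the direction of $q$. By \eqref{eq:cxi} and
$w_0-w_m\lesssim w_0/|q|$, the last integral equals
$\frac{n}{2(n-1)}\xi\ell^{\xi-2}(1+O(\xi+\ell))$. A direct calculation gives
\[
\big((n+1)|y|^2I-2y\otimes y\big):\nabla^2|y|^\omega
=(n-1)\,\omega(\omega+n)|y|^\omega .
\]
Therefore
\[
\nabla^2\Gamma(Y):\cQ_\ell(L,L)
=\xi\ell^{\xi-2}\lambda(\omega)|Y|^\omega\big(1+O(\xi+\ell)\big).
\]

\noindent{\bf Step 2 (The remainder):}
Insert \eqref{eq:decomp} in $\cQ_\ell(f,f)$. By \eqref{eq:kernel} and
\eqref{eq:R1}, the term $\cQ_\ell(R,R)$ contributes
$O(\xi\ell^{\xi-2}\ep^2\alpha^p)$ to the right side of \eqref{eq:flow}. The two
mixed terms obey the same bound, by \eqref{eq:kernel} and \eqref{eq:R2} with
$\Psi(y)=y_l\,\partial_i\partial_j\Gamma(y)$. The forcing contributes
$O(\alpha^{p-2})$, which is $O(\alpha^p)$. Since
$\partial_\ell\log\nu=\xi\ell^{\xi-1}/\nu\le1/\ell$, we conclude that
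\begin{equation}\label{eq:ode}
\Big|\partial_\ell\E|Y_\ell|^\omega
+\lambda(\omega)\,(\partial_\ell\log\nu)\,\E|Y_\ell|^\omega\Big|
\lesssim\big(1+\xi\,\partial_\ell\log\nu\big)\,\alpha(\ell)^p,\qquad\ell\le\ell_0 .
\end{equation}

\noindent{\bf Step 3 (Integration):}
Take $\omega=p$, divide by $\alpha^p$ and integrate over $[\ell,\ell_0]$. Both
$\alpha(\ell_0)$ and $\nu(\ell_0)$ are comparable to $1$, so
\begin{equation}\label{eq:alpha}
\big|\log\alpha(\ell)^p+\lambda(p)\log\nu(\ell)\big|\lesssim1+\xi\,|\log\nu(\ell)| .
\end{equation}
By \eqref{eq:S2} the gradient of $f$ exists in mean square. The inequalities of
Jensen and Fatou then give $\alpha(\ell)\to\|\nabla f(0)\|_p$ as $\ell\to0$.
Since $\nu(0)=2\kappa$, we obtain \eqref{eq:diss}.

Now let $|z|=\ell=r\le\ell_0$. By \eqref{eq:R1},
\begin{equation}\label{eq:incr}
\|f(z)-f(0)-z\cdot Y_r\|_p\lesssim\ep\,r\alpha(r).
\end{equation}
By isotropy $\|z\cdot Y_r\|_p=c\,r\alpha(r)$ with $c=c(n,p)>0$. After decreasing
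$\xi_0$ and $\ell_0$, it follows that $S_p(r)$ is comparable to
$r^p\alpha(r)^p$. If $\kappa\le r^\xi$, then $r^\xi\le\nu(r)\le3r^\xi$, and
\eqref{eq:alpha} becomes \eqref{eq:main}. For $r\in[\ell_0,1]$ the claim follows
from \eqref{eq:S2} and the moment bounds.
\end{proof}

\subsection{The Lognormal Law}

\begin{proof}[Proof of Theorem \ref{thm:lognormal}]
{\bf Step 1 (Large scales are Gaussian):}
Write $\chi(z)=\int e^{iq\cdot z}\hat\chi(q)\,\dee q$. For $k=1$ we have
$X_\ell=g(\ell)I$, where
\[
g(\ell)=\frac1n\int|q|^2e^{-\ell^2|q|^2}\hat\chi(q)\,\dee q,\qquad
\int_0^\infty\ell g(\ell)\,\dee\ell=\frac{\chi(0)}{2n}.
\]
Fix $v\in\R^n$ and $\ell_1>1$, and let $\phi(\ell)=\E e^{iv\cdot Y_\ell}$. By
\eqref{eq:S2} and \eqref{eq:kernel},
$\E|\cQ_\ell(f,f)|\lesssim\xi(1+\ell)\ell^{-2}$. On $[\xi,\ell_1]$, equation
\eqref{eq:flow} therefore reads
\[
\nu\phi'=|v|^2\ell g(\ell)\,\phi+O(\xi/\ell),
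\]
and $\nu\to1$ uniformly on this interval. Also
$|\phi(\ell_1)-1|\lesssim|v|/\ell_1$. Integrate, pass to the limit, and then let
$\ell_1\to\infty$. We find that $Y_\xi$ converges in law to a centered Gaussian
vector $\mathcal G$ with covariance $\chi(0)I/n$.

\medskip
\noindent{\bf Step 2 (The cascade):}
Eventually $r<\xi$. By \eqref{eq:alpha} with $p=4$, the vectors $Y_\ell$,
$r\le\ell\le\xi$, are bounded in $L^4(\Omega)$. Integrating \eqref{eq:ode} over
$[r,\xi]$ gives, for $\mathrm{Re}\,\omega=3$,
\[
\E|Y_r|^\omega\longrightarrow e^{\tau\lambda(\omega)}\E|\mathcal G|^\omega
=\E|\Xi\,\mathcal G|^\omega .
\]
Here $\Xi$ is the lognormal factor in the statement, independent of
$\mathcal G$. By L\'evy's continuity theorem, the law of $\log|Y_r|$ weighted by
$|Y_r|^3$ converges to the corresponding measure for $\Xi\mathcal G$. Thus the
law of $|Y_r|$ converges vaguely on $(0,\infty)$ to that of $|\Xi\mathcal G|$.
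The limit has mass one, so the convergence is weak. By isotropy
$Y_r\to\Xi\mathcal G$ in law, and \eqref{eq:incr} finishes the proof.
\end{proof}

\section{Zero Modes and Complete Expansions}\label{sec:zero}

In this section $p=2N$ is even. We write $a,b,c,e$ for indices in
$\{1,\dots,2p\}$, and $x_{ab}=x_a-x_b$.

\subsection{An Associated Elliptic Problem}

We identify translation invariant functions of $\x$ with functions on
$V=\{\x:\sum_ax_a=0\}$, which has dimension $d=(2p-1)n$. Let $B_R$ be the closed
ball of radius $R$ in $V$, and let
\[
\Sigma=\{\min_{a\ne b}|x_{ab}|=0\},\qquad\Sigma_\delta=\{\min_{a\ne b}|x_{ab}|<\delta\}.
\]
A function is \emph{admissible} if it is invariant under $O(n)$ and under
permutations of the $p$ pairs $(x_i,x_{p+i})$, and changes sign when the two
points of a pair are exchanged. The function $u$ in \eqref{eq:u} is admissible.
Moreover $S_p(r)=u(r\mathbf e)$, where $\mathbf e$ is the configuration
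$x_i=-x_{p+i}=e_1/2$. Define
\begin{equation}\label{eq:M}
\cM_{\kappa,m}=\kappa\Delta-\sum_{a<b}D_m(x_{ab}):\nabla_a\otimes\nabla_b,
\qquad\cM_0=\cM_{0,0}.
\end{equation}
On $V$ this operator has the form
$\mathbf a:\nabla^2=\Div(\mathbf a\nabla)$, where for $v\in V$
\[
v\cdot\mathbf a(\x)v=\kappa|v|^2
+\frac12\int\Big|\Pi_q\sum_ae^{iq\cdot x_a}v_a\Big|^2w_m(q)\,\dee q .
\]
The operator $\cM_0$ is smooth and elliptic off $\Sigma$. Indeed, if the integral
vanishes, then restricting to a generic ray shows that $\Pi_qv_a=0$ for all $a$
and almost all $q$, so $v=0$. On functions of a single difference $x_{ab}$, the
operator $\cM_{\kappa,m}$ acts as $(2\kappa I+D_m):\nabla^2$.

\begin{lem}\label{lem:hopf}
We have $u\in C^2(V)$. For $\kappa^{1/\xi}\le r\le1$, the function
$u^r=u(r\,\cdot)/S_p(r)$ satisfies
\[
|u^r(\x)|\le C(1+|\x|)^p,\qquad
|\cM_{\kappa r^{-\xi},mr}\,u^r(\x)|\le Cr^2(1+|\x|)^p .
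\]
\end{lem}

\begin{proof}
Take $\Gamma(y)=y_1\cdots y_p$ in \eqref{eq:steady}. By translation invariance
the terms containing $c_0$ cancel. What remains is the Hopf equation for the
$p$-point correlation function. Since $u$ is a signed sum of such functions,
$\cM_{\kappa,m}u=-h$ in distributions, where
\[
h=\sum_{i<j}\big[\chi(x_{ij})-\chi(x_{i,p+j})-\chi(x_{p+i,j})+\chi(x_{p+i,p+j})\big]\,
\E\prod_{l\ne i,j}\big(f(x_l)-f(x_{p+l})\big).
\]
By \eqref{eq:S2} and the moment bounds, $u$ and $h$ are Lipschitz. So $u$ is a
weak solution of $\Div(\mathbf a\nabla u)=-h$. The matrix $\mathbf a$ is
H\"older continuous and uniformly elliptic. On any ball, Schauder theory gives a
classical solution of $\mathbf a:\nabla^2v=-h$ with the boundary values of $u$.
It is also a weak solution, so it equals $u$ by the maximum principle.

The first bound follows from H\"older's inequality and \eqref{eq:subadd}. In the
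same way $|h(r\x)|\le Cr^2S_p(r)^{1-2/p}(1+|\x|)^p$. Since
$\cM_{\kappa r^{-\xi},mr}u^r=-r^\gamma h(r\,\cdot)/S_p(r)$ and
$S_p(r)^{2/p}\ge S_2(r)\gtrsim r^\gamma$, the second bound follows.
\end{proof}

The following lemma substitutes for elliptic estimates near the collision set.

\begin{lem}\label{lem:thin}
Let $\cM=\cM_{\kappa,m}$ with $\kappa,m\in(0,1]$ and $v\in C^2(B_2)$, or let
$\cM=\cM_0$ and let $v$ be a bounded $C^2$ function on $B_2\setminus\Sigma$. Then
for $\delta\in(0,1)$
\[
\sup_{B_1}|v|\le\sup_{B_2\setminus\Sigma_\delta}|v|
+C\delta^{\gamma/2}\sup_{B_2}\big(|v|+|\cM v|\big),
\]
where $\Sigma$ is omitted from the suprema in the second case. The constant
$C=C(n,p,\xi)$ is uniform in $\xi\in(0,1]$.
\end{lem}

\begin{proof}
We may assume that the last supremum equals $1$. Let $0\le\varphi\le1$ be smooth
and radial on $\R^n$, equal to $1$ for $|z|\le\delta$ and to $0$ for
$|z|\ge2\delta$. Define a radial function $g$ by $g(0)=0$ and
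\[
g'(r)=\frac{\int_{|z|<r}\varphi}{|S^{n-1}|\,r^{n-1}A(r)} .
\]
Then $(2\kappa I+D_m):\nabla^2g=\varphi$. If $\kappa>0$, then $g\in C^2$ by the
argument of Lemma \ref{lem:hopf}. For $r\le4$, \eqref{eq:A} gives
\[
g'(r)\le C\min(r,\delta)^nr^{1-n-\xi}\le C\delta^{\gamma/2}r^{\gamma/2-1}.
\]
Hence $w=\sum_{a<b}g(x_{ab})$ satisfies $0\le w\le C\delta^{\gamma/2}$ on $B_2$,
and $\cM w\ge1$ on $\Sigma_\delta$.

Fix $\x_0\in B_1$ and let $\Theta=\pm v-|\x-\x_0|^2+C_1w$. For a large constant
$C_1$ we have $\cM\Theta>0$ on $\Sigma_\delta\cap B_2$. The maximum of $\Theta$
over $\x_0+B_1$ is therefore attained either outside $\Sigma_\delta$, or on the
boundary sphere, where $\Theta\le C_1w$. This bounds $\pm v(\x_0)$ as claimed.

In the second case subtract $\ep\sum_{a<b}|x_{ab}|^{\gamma-n}$ from $\Theta$.
This function is annihilated by $\cM_0$ and keeps the maximum away from
$\Sigma$. Then let $\ep\to0$.
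\end{proof}

\subsection{Relaxation to the Zero Mode}

Let $\cZ_\mu$ be the space of admissible smooth solutions of $\cM_0v=0$ on
$V\setminus\Sigma$ such that $\sup|v|/(1+|\x|)^\mu<\infty$. It is invariant under
dilations.

\begin{prop}\label{prop:relax}
Fix $n$, $\xi$, $p$ and numbers $p\gamma/2\le\mu_0<\mu_1$. Let $\|\cdot\|$ be a
norm equivalent to $\sup|v|/(1+|\x|)^{\mu_1}$ on admissible functions. Let a
function $H$, a linear functional $\pi$ and a constant $K\ge1$ satisfy
\[
\pi(H)=1,\qquad\|H\|\le K,\qquad|\pi(v)|\le K\|v\| .
\]
Suppose that, for some $\Lambda$ with $\Lambda^{\mu_0}\ge2$, the operator
$Tv=\Lambda^{\mu_0}v(\cdot/\Lambda)$ satisfies
\begin{equation}\label{eq:flat}
\|Tv-\pi(v)H\|\le\frac{\|v\|}{8K^2}\qquad\text{for all }v\in\cZ_{\mu_1}.
\end{equation}
Then \eqref{eq:conv} holds for a continuous function $Z$ that depends only on
$p,n,\xi$. It is homogeneous of a degree $\zeta\in(0,p\gamma/2]$, it solves
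$\cM_0Z=0$ in distributions on $V$, and $\|Z\|\le4K|\pi(Z)|$.
\end{prop}

\begin{proof}
{\bf Step 1 (A Liouville theorem):}
Consider the cone of $v\in\cZ_{\mu_1}$ with $\|v\|\le4K|\pi(v)|$. For $v$ in the
cone, \eqref{eq:flat} gives
\begin{equation}\label{eq:cone}
|\pi(Tv)-\pi(v)|\le\tfrac12|\pi(v)|,\qquad\|Tv\|\le2K|\pi(v)|,
\end{equation}
so $Tv$ is in the cone. For $v$ outside the cone, \eqref{eq:flat} gives
$\|Tv\|\le\frac12\|v\|$. If $v$ lies outside the cone, then so does every
$T^{-j}v$, and hence $\|T^{-j}v\|\ge2^j\|v\|>0$.

Choose $\mu\in(\mu_0,\mu_1)$ with $\Lambda^{\mu-\mu_0}<2$. For $v\in\cZ_\mu$ we
have $\|T^{-j}v\|=O(\Lambda^{j(\mu-\mu_0)})$. So $\cZ_\mu$ lies in the cone,
$\pi$ is injective on it, and $\dim\cZ_\mu\le1$. By dilation invariance, a
nonzero element of $\cZ_\mu$ is homogeneous of some degree $\zeta$. It is bounded
near the origin, so $\zeta\ge0$. The first inequality in \eqref{eq:cone} excludes
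$\zeta=0$.

\medskip
\noindent{\bf Step 2 (Blow-up limits):}
Take any sequence of steady states and scales with
$r_j+\kappa_jr_j^{-\xi}\to0$, and let $u_j=u^{r_j}$. By \eqref{eq:IR}, the
coefficients of the operators in Lemma \ref{lem:hopf} converge locally uniformly
to those of $\cM_0$. By the De Giorgi--Nash estimate, a subsequence of $u_j$
converges locally uniformly off $\Sigma$. By bounded convergence the limit
$u_\infty$ solves $\cM_0u_\infty=0$ in distributions on $V$, and it is smooth off
$\Sigma$. Apply Lemma \ref{lem:thin} to $u_j(R\,\cdot)$, and let $j\to\infty$ and
then $\delta\to0$. This gives
\begin{equation}\label{eq:noloss}
\limsup_j\,\sup_{B_R}|u_j|\le\sup_{B_{2R}\setminus\Sigma}|u_\infty|
\qquad\text{for every }R>0 .
\end{equation}
As $u_j(\mathbf e)=1$, we have $u_\infty\ne0$.

\medskip
\noindent{\bf Step 3 (Record scales):}
For $\mu'\in(p\gamma/2,\mu]$, call a dyadic number $r\le1$ a
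\emph{$\mu'$-record} if it maximizes $s^{-\mu'}S_p(s)$ among dyadic $s\in[r,1]$.
Recall that $S_p\le C$, and that $S_p(s)\ge S_2(s)^{p/2}\ge cs^{p\gamma/2}$ in
the inertial range. So for each $r_1\in(0,1)$ there is $r_2\in(0,r_1)$ such that
\begin{equation}\label{eq:record}
[r_2,r_1]\text{ contains a $\mu'$-record whenever }\kappa\le r_2^\xi .
\end{equation}
If each $r_j$ in Step 2 is within a factor of two of a $\mu'$-record, then
$u_\infty\in\cZ_{\mu'}$, by H\"older's inequality and \eqref{eq:subadd}. Such
sequences exist by \eqref{eq:record} and Lemma \ref{lem:exist}. Thus $\cZ_\mu$ is
a line, spanned by a function $Z$ of degree $\zeta\in(0,p\gamma/2]$.

Along such a sequence $u_\infty$ is a multiple of $Z$, so \eqref{eq:noloss} gives
\[
\limsup_j\,\sup_{s\le t}\frac{S_p(sr_j)}{S_p(r_j)}\le Ct^\zeta .
\]
For $\x,\x'\in B_R$, H\"older's inequality gives
\[
|u_j(\x)-u_j(\x')|^p\le C_R\sup_{s\le|\x-\x'|}\frac{S_p(sr_j)}{S_p(r_j)} .
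\]
Hence the convergence is locally uniform on all of $V$, and $Z$ extends
continuously. Normalizing $Z(\mathbf e)=1$, we get $u_\infty=Z$.

\medskip
\noindent{\bf Step 4 (Propagation):}
Since $\zeta<\mu$, Step 3 provides $\ep_0\in(0,1)$ with the following property.
If $r$ is a $\mu$-record and $r+\kappa r^{-\xi}\le\ep_0$, then
$S_p(r/2)\ge2^{-\mu}S_p(r)$, so that $r/2$ is a $\mu$-record too. Start from
\eqref{eq:record} with $r_1=\ep_0/2$. By induction, every dyadic $r\le r_2$ with
$\kappa r^{-\xi}\le\ep_0/2$ is a $\mu$-record. Step 3 therefore applies to every
sequence in Step 2, which proves \eqref{eq:conv}.
\end{proof}

At $\x=\mathbf e/2$, the limit \eqref{eq:conv} says that
$S_p(r/2)/S_p(r)\to2^{-\zeta}$. We multiply over dyadic scales, and use
\eqref{eq:subadd} for a bounded number of scales at the two ends of the inertial
range. This gives $S_p(r)=r^{\zeta+o(1)}$. To prove Theorem \ref{thm:zero} it
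remains to verify \eqref{eq:flat} and to expand $\zeta=\zeta_p$.

\subsection{Proof of Theorem \ref{thm:zero} for Small $\xi$}

\begin{proof}
Here $n$ and $p$ are fixed. Let $S$ be the unit sphere of $V$, with $L^2$ pairing
$(\,,)$, and let $z_i=x_i-x_{p+i}$. Summing over the pairings $P$ of
$\{1,\dots,p\}$, put
\[
H=\sum_P\prod_{\{i,j\}\in P}z_i\cdot z_j,\qquad\pi(v)=\frac{(v,H)}{(H,H)},\qquad
\|v\|=\sup\frac{|v|}{(1+|\x|)^{p+1}},
\]
and $\mu_0=p$, $\mu_1=p+1$.

An admissible polynomial is odd in each $z_i$ and even under $\x\mapsto-\x$. If
its degree is at most $p+1$, it is therefore a symmetric, $O(n)$-invariant
multilinear form in $z_1,\dots,z_p$. Such a form is a multiple of $H$, which is
harmonic.

\medskip
\noindent{\bf Step 1 (Verification of \eqref{eq:flat}):}
Let $\xi_j\to0$, and let $v_j\in\cZ_{p+1}$ be zero modes for $\xi_j$ with
$\|v_j\|=1$. Off $\Sigma$, the coefficients of $\cM_0$ converge smoothly to those
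of $-\sum_{a<b}\nabla_a\cdot\nabla_b$, which equals $\frac12\Delta$ on $V$. So a
subsequence converges locally uniformly off $\Sigma$ to a harmonic function. The
set $\Sigma$ is a finite union of subspaces of codimension $n\ge2$, and is
removable for bounded harmonic functions. The limit is thus an admissible
polynomial of degree at most $p+1$, say $cH$, and $\pi(v_j)\to c$.

Lemma \ref{lem:thin}, applied to $v_j-cH$, shows that the convergence is uniform
on $B_1\setminus\Sigma$. Hence $Tv_j\to cH$ uniformly on
$B_\Lambda\setminus\Sigma$. Outside $B_\Lambda$ both functions are bounded by
$C\Lambda^{-1}|\x|^{p+1}$. Therefore
\[
\limsup_j\|Tv_j-\pi(v_j)H\|\le C\Lambda^{-1},
\]
with $C$ independent of $\Lambda$ and of the sequence. Fixing $\Lambda$ large, we
obtain \eqref{eq:flat} for all small $\xi$.

\medskip
\noindent{\bf Step 2 (The formal series):}
For a function $\phi$ on $S$, let $\cP_\xi(s)\phi$ be the restriction to $S$ of
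$\cM_0(|\x|^s\phi(\x/|\x|))$. It is a quadratic polynomial in $s$. Testing against
\begin{equation}\label{eq:test}
|\x|^{\gamma-d-s}\,\psi(\x/|\x|)\,\vartheta(\log|\x|),\qquad\vartheta\in C_c^\infty(\R),
\end{equation}
shows that its adjoint is $\cP^*_\xi(s)=\cP_\xi(\gamma-d-s)$, because the terms
containing $\vartheta'$ and $\vartheta''$ integrate to zero. At $\xi=0$ both
operators equal $\frac12(\Delta_S+s(s+d-2))$.

By \eqref{eq:D0}, the derivatives in $\xi\in[0,1]$ of the coefficients of
$\cP_\xi(s)$ are bounded by powers of $1+\sum_{a<b}|\log|x_{ab}||$, which lies in
every $L^t(S)$, $t<\infty$. So $\cP_\xi(s)$ has a Taylor expansion in $\xi$ to any
order, as a map from $\bigcap_tW^{2,t}(S)$ to $\bigcap_tL^t(S)$. On admissible
functions in these spaces, $\cP_0(p)$ has kernel $\R H$ and, by the
Calder\'on--Zygmund estimates, range $H^\perp$. We can therefore solve
$\cP_\xi(s)\phi=0$ in formal power series
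\[
s=p+\sum_{j\ge1}s_j\xi^j,\qquad\phi=H+\sum_{j\ge1}\phi_j\xi^j,\qquad(\phi_j,H)=0 .
\]
Indeed, at order $j$ the equation prescribes
$\cP_0(p)\phi_j+\frac12(2p+d-2)s_jH$ in terms of earlier coefficients, and this
determines $s_j$ and $\phi_j$.

In the same way we solve $\cP^*_\xi(s')\psi=0$. Then
$((\cP_\xi(s)-\cP_\xi(s'))\phi,\psi)=0$. The left side is $s-s'$ times a series
with nonzero constant term, so $s'=s$.

\medskip
\noindent{\bf Step 3 (Comparison):}
Let $s^J$ and $\psi^J$ be these series truncated at order $J$. Then
$\cP^*_\xi(s^J)\psi^J=O(\xi^{J+1})$ in $L^1(S)$. Let $v=Z/\pi(Z)$, so that
$\|v\|\le4K$. It is a locally bounded distributional solution on $V$, so we may
test it against \eqref{eq:test} with $s=\zeta_p$ and $\psi=\psi^J$. This gives
$(v,\cP^*_\xi(\zeta_p)\psi^J)=0$. Subtracting, we find
\[
(\zeta_p-s^J)\Big[\tfrac12(\zeta_p+s^J+d-2)(H,H)+O(\xi)\Big]=O(\xi^{J+1}).
\]
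As $0<\zeta_p\le p$, it follows that $\zeta_p=s^J+O(\xi^{J+1})$. The first
coefficient is identified by Theorem \ref{thm:real}, which gives \eqref{eq:GK}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:zero} in Large Dimension}

\begin{proof}
Here $\xi$ and $p$ are fixed, $n\ge2p$, and constants are independent of $n$.

\medskip
\noindent{\bf Step 1 (The transformed problem):}
An $O(n)$-invariant function on $V$ depends only on the $\binom{2p}2$ numbers
$\rho_{ab}=|x_{ab}|^\gamma$. Let $\one$ be the vector $\rho$ whose entries all
equal $1$. It corresponds to a regular simplex. On a ball
$|\rho-\one|\le c_1$ that does not depend on $n$, the map $\x\mapsto\rho$ has a
smooth right inverse, given by the square root of the Gram matrix.

By \eqref{eq:D0} we have $\cM_0\rho_{ab}=\gamma n$. The chain rule gives
\begin{equation}\label{eq:rho}
\frac1{\gamma n}\cM_0=\one\cdot\nabla_\rho+\frac1{2n}Q(\rho):\nabla^2_\rho,\qquad
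Q_{ab,ce}=\gamma\,\frac{x_{ab}\cdot(\square D_0)\,x_{ce}}{|x_{ab}|^\xi|x_{ce}|^\xi},
\end{equation}
where $\square g=g(x_{ae})+g(x_{bc})-g(x_{ac})-g(x_{be})$. All inner products of
differences are linear in the $\rho_{ab}^{2/\gamma}$, since
$x_{ab}\cdot x_{ce}=\frac12\square|\cdot|^2$. Thus
$Q=Q^0+\frac1{n-1}Q^1$, where $Q^0$ and $Q^1$ are independent of $n$, homogeneous
of degree one and smooth near $\one$, and
\begin{equation}\label{eq:Q0}
Q^0_{ab,ce}=\frac\gamma2\,
\frac{(\square|\cdot|^2)(\square|\cdot|^\xi)}{|x_{ab}|^\xi|x_{ce}|^\xi}.
\end{equation}
The entries of $Q^0(\one)$ are $2\gamma$, $\gamma/2$ or $0$, according as the edges
$ab$ and $ce$ are equal, adjacent or disjoint. So
$Q^0(\one)=\gamma I+\frac\gamma2B^{\mathsf T}B$, with $B$ the incidence matrix of
the complete graph. In particular it is positive definite.

Let $\varepsilon=n^{-1/2}$ and $\rho=\one+\varepsilon y$. If $v$ is a zero mode,
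then $\tilde v(s,y)=v(s(\one+\varepsilon y))$ solves
\begin{equation}\label{eq:parab}
s\,\partial_s\tilde v+\cA_\varepsilon\tilde v=0,\qquad
\cA_\varepsilon=-y\cdot\nabla+\tfrac12Q(\one+\varepsilon y):\nabla^2,\qquad
|\varepsilon y|<c_1 .
\end{equation}
The limit $\cA_0$ is an Ornstein--Uhlenbeck operator. Let $(\,,)$ be the $L^2$
pairing of its invariant measure, the centered Gaussian law with covariance
$\frac12Q^0(\one)$. Put
\[
\Delta_{ij}=y_{ij}-y_{i,p+j}-y_{p+i,j}+y_{p+i,p+j},\qquad
H=\sum_P\prod_{\{i,j\}\in P}\Delta_{ij}.
\]
Every monomial in an admissible polynomial in $y$ must involve each of the $p$
pairs. So it has degree at least $N$, and an admissible polynomial of degree $N$
is a multiple of $H$.

Fix a radial cutoff $0\le\vartheta\le1$, equal to $1$ near the origin and
supported in the open ball of radius $c_1$. With
$\vartheta_\varepsilon=\vartheta(\varepsilon y)$ we take
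\[
\mu_0=N\gamma,\qquad\mu_1=(N+1)\gamma,\qquad
\|v\|=\sup\frac{|v|}{(1+|y|)^{N+1}},\qquad
\pi(v)=\frac{(v,\vartheta_\varepsilon H)}{(H,\vartheta_\varepsilon H)}.
\]
The constant $K$ in Proposition \ref{prop:relax} is then independent of $n$.

\medskip
\noindent{\bf Step 2 (A global bound):}
Run the diffusion generated by $(\gamma n)^{-1}\cM_0$ from a point off $\Sigma$.
By \eqref{eq:rho},
\[
\rho(t)=\rho(0)+t\one+M(t),\qquad\dee[M_{ab}]=\frac{2\gamma}n\rho_{ab}\,\dee t,
\]
with $M$ a local martingale. Each $\rho_{ab}$ is a multiple of a squared Bessel
process of dimension $2n/\gamma>2$. The diffusion therefore neither reaches
$\Sigma$ nor explodes, and $\sup_{t\le1}|\rho(t)|$ has all moments. Hence
$v(\rho(t))$ is a martingale for $v\in\cZ_{\mu_1}$. By the
Burkholder--Davis--Gundy inequality,
\[
\E|\sqrt n\,M(t)|^{N+1}\le C(1+|\rho(0)|)^{(N+1)/2},\qquad t\le1 .
\]
Start at $\rho(0)=s(\one+\varepsilon y)$ and stop at time $1-s$. The final point
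has $y$-coordinate $sy+\sqrt n\,M(1-s)$. We conclude that
\begin{equation}\label{eq:global}
|\tilde v(s,y)|\le C\|v\|\,(1+s|y|)^{N+1},\qquad0<s\le1,
\end{equation}
wherever $\tilde v$ is defined.

\medskip
\noindent{\bf Step 3 (Verification of \eqref{eq:flat}):}
Let $n_j\to\infty$, and let $v_j\in\cZ_{\mu_1}$ have $\|v_j\|=1$. By
\eqref{eq:parab}, \eqref{eq:global} and interior parabolic estimates, a
subsequence of $\tilde v_j$ converges locally uniformly for $0<s<1$. The limit
$w$ solves $s\partial_sw+\cA_0w=0$ and has polynomial growth. We may assume that
$\tilde v_j(1,\cdot)$ converges weak-$*$ on compact sets to some $w_1$. Testing
\eqref{eq:parab} shows that $w(s)\to w_1$ weakly as $s\to1$. So Mehler's formula
applies:
\[
w(s,y)=\E\,w_1\big(sy+\sqrt{1-s^2}\,\mathcal G\big)=\sum_{l\ge0}s^lh_l(y),
\]
where $\mathcal G$ has the invariant law and $h_l$ is the Hermite component of
$w_1$ of degree $l$. The $h_l$ are admissible. Hence $h_l=0$ for $l<N$, and
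$h_N=cH$ with $c=\lim\pi(v_j)$.

The function $(s,\eta)\mapsto\E w_1(\eta+\sqrt{1-s^2}\,\mathcal G)$ has bounded
derivatives for $|s|\le\frac12$ and $|\eta|\le1$. Taylor's formula in $s$ gives
\[
|w(s,y)-cs^NH(y)|\le Cs^{N+1}(1+|y|)^{N+1},\qquad s\le\tfrac12,\quad s|y|\le1 .
\]
For $s|y|\ge1$, both $\tilde v_j(s,y)$ and $cs^NH(y)$ are bounded by the right
side, by \eqref{eq:global}. Since $Tv_j=s^{-N}\tilde v_j(s,\cdot)$ with
$s=\Lambda^{-\gamma}$, we obtain
\[
\limsup_j\|Tv_j-\pi(v_j)H\|\le C\Lambda^{-\gamma}.
\]
Fixing $\Lambda$ large proves \eqref{eq:flat} for all large $n$.

\medskip
\noindent{\bf Step 4 (The expansion):}
Expand $\cA_\varepsilon\sim\sum_j\varepsilon^j\cA^{(j)}$, using
$(n-1)^{-1}=\varepsilon^2/(1-\varepsilon^2)$. The $\cA^{(j)}$ and their adjoints for
$(\,,)$ preserve admissible polynomials. On these, $\cA_0+N$ has kernel $\R H$
and range $H^\perp$. So there is a unique formal eigenvalue
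$-\lambda(\varepsilon)$ of $\cA_\varepsilon$, with $\lambda(0)=N$, whose formal
eigenfunction is admissible and begins with $H$. The same holds for the adjoint,
with a formal eigenfunction $\psi$, and pairing the two equations shows that the
eigenvalues agree. The operator is invariant under
$(\varepsilon,y)\mapsto(-\varepsilon,-y)$, so $\lambda$ is a series in
$\varepsilon^2=1/n$.

Let $\lambda^J$ and $\psi^J$ be the truncations at order $J$. Then
\[
|(\cA_\varepsilon^*+\lambda^J)(\vartheta_\varepsilon\psi^J)|
\le C_J\,\varepsilon^{J+1}(1+|y|)^{C_J}.
\]
The function $v=Z/\pi(Z)$ has $\|v\|\le4K$. By homogeneity and \eqref{eq:parab},
it solves $(\cA_\varepsilon+\zeta_p/\gamma)v=0$. Pairing this equation with
$\vartheta_\varepsilon\psi^J$ gives
\[
(\zeta_p/\gamma-\lambda^J)\big[(H,H)+O(\varepsilon)\big]=O(\varepsilon^{J+1}).
\]
Thus $\gamma\lambda$ is the asymptotic expansion of $\zeta_p$.

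\medskip
\noindent{\bf Step 5 (The first coefficient):}
The second derivative of $H$ in $y_{ab}$ and $y_{ce}$ vanishes unless $a,b,c,e$
lie in four different pairs. For such edges, \eqref{eq:Q0} gives
\[
Q_{ab,ce}(\one+\varepsilon y)
=\varepsilon^2\Big[\frac\xi\gamma(y_{ae}+y_{bc}-y_{ac}-y_{be})^2+q_1\Big]
+O(\varepsilon^3),
\]
where, by symmetry, the constant $q_1=Q^1_{ab,ce}(\one)$ is the same for all of
them. In particular $\cA^{(1)}H=0$.

Let $a,b,c,e$ run over four different pairs $i,j,k,l$, and sum the bracket with
the signs of $\Delta_{ij}\Delta_{kl}$. Every term that misses one of the four
indices cancels. Only $2y_{ae}y_{bc}+2y_{ac}y_{be}$ survives, and the sum equals
\[
\frac{2\xi}\gamma\big(\Delta_{il}\Delta_{jk}+\Delta_{ik}\Delta_{jl}\big).
\]
So $\cA^{(2)}$ acts on a pairing by choosing two of its blocks and pairing their
four elements in the two other ways. Each pairing is produced $2\binom N2$ times,
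and
\[
\cA^{(2)}H=\frac{2\xi}\gamma N(N-1)H .
\]
Therefore $\zeta_p=N\gamma-2N(N-1)\xi/n+O(n^{-2})$, which is \eqref{eq:CFKL}.
\end{proof}

\section{Appendix}

We include the standard construction of steady states, in order to record that
their moments are bounded uniformly.

\begin{lem}\label{lem:exist}
Let $f_t$ solve \eqref{eq:spde} with $f_0=0$. The laws
$T^{-1}\int_0^T\mathrm{Law}(f_t)\,\dee t$ are tight, and their limit points as
$T\to\infty$ are steady states. The constants $M_s$ can be chosen independently
of $\kappa$ and $m$, and uniformly in $\xi\in(0,1]$.
\end{lem}

\begin{proof}
Since $\kappa>0$, the equation is coercive in $L^2((1+|x|^2)^{-n}\dee x)$ and has
a unique variational solution \cite{KR}. By uniqueness its law is invariant under
translations and under $O(n)$. Let $P_t$ be the Markov semigroup generated by
$(2\kappa I+D_m):\nabla^2$, and let
\[
G(z)=\int_{|z|}^\infty\frac{\int_{|y|<s}\chi}{|S^{n-1}|\,s^{n-1}A(s)}\,\dee s .
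\]
By \eqref{eq:A} and our hypothesis on $\chi$, we have $|G|\le C_0$ with a uniform
constant. The generator maps $G$ to $-\chi$, so
$|\int_0^tP_s\chi\,\dee s|=|G-P_tG|\le2C_0$.

Suppose first that $w_m$ is restricted to a large ball, so that the velocity is
smooth. Let $K_s$ be the law, given the velocity, of a diffusing particle run
backward from $(t,x)$ for a time $s$. By the method of stochastic characteristics
\cite{Ku}, the value $f_t(x)$ is conditionally a centered Gaussian variable with
variance $U_t$, where
\[
U_s=\int_0^s\iint\chi(y-y')\,K_{s'}(\dee y)K_{s'}(\dee y')\,\dee s' .
\]
This process is nondecreasing, because $\chi$ is positive definite. The velocity
has independent increments, and the separation of two particles has semigroup
$P_t$. So the conditional expectation of $U_t-U_s$, given the velocity on
$[t-s,t]$, is at most $2C_0$. From $U_t^j=j\int_0^t(U_t-U_s)\,\dee(U_s^{j-1})$ we
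get $\E U_t^j\le j!\,(2C_0)^j$.

As the restriction on $w_m$ is removed, the functions $G$ converge uniformly,
since $A\ge2\kappa$. The solutions converge by the energy estimate. Fatou's lemma
then gives the moment bounds for \eqref{eq:spde}, uniformly in $t$.

Finally, the energy identity
$\partial_t\E f^2+2\kappa\E|\nabla f|^2=\chi(0)$ and homogeneity give tightness of
the time averages in the weighted $L^2$ space. By It\^o's formula they satisfy
\eqref{eq:steady} up to an error $O(1/T)$, and the moment bounds allow us to pass
to the limit. A homogeneous field with these moments has a version that is
continuous into every $L^s(\Omega)$.
\end{proof}

\end{document}
```

Typesetting correction: in the proof of Lemma 3.2, `\les\relax sim` should read `\lesssim`.
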